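# The Extension Theorem for unitary representations of topological full groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal G$ be a minimal groupoid of germs over the Cantor set, with alternating full group $A$. Matte Bon proved that a homomorphism from $A$ to the full group of another étale groupoid either has a free germ or extends to a symmetric power of $\mathcal G$. We generalise this theorem to homomorphisms into the unitary group of an arbitrary C\*-algebra. This classifies the irreducible representations of $A$ that do not weakly contain the regular representation, in terms of the symmetric powers. As applications, the full C\*-algebra of Thompson's group $V$ has exactly three simple quotients, and the closed ideals of the C\*-algebra of a Juschenko–Monod group form a chain. We also determine the form of the indecomposable characters of the full group of every free minimal Cantor action.

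## 1. Introduction

Throughout, $X$ is a Cantor space and $\mathcal G$ is a minimal groupoid of germs over $X$. Unless stated otherwise, $\mathcal G$ need not be Hausdorff, amenable or second countable. Let $\mathsf F(\mathcal G)$ be its topological full group and $A=\mathsf A(\mathcal G)$ its alternating full group [N]. We fix a group $\Gamma$ with $A\le\Gamma\le \mathsf F(\mathcal G)$.

Let $X^{\le r}$ be the compact space of subsets of $X$ with at most $r$ points, and let $\mathcal K_r$ be the groupoid of germs of the action of $\mathsf F(\mathcal G)$ on it. Then $\mathcal K_r=\{\varnothing\}\sqcup\mathcal G^{[r]}$, where $\mathcal G^{[r]}$ is Matte Bon's symmetric power. We write $\mathcal G^{(r)}$ for the restriction of $\mathcal K_r$ to the open set $X^{(r)}$ of subsets with exactly $r$ points.

### Known results

**Extension Theorem** (Matte Bon [MB, Theorems 1.3 and 7.1]). *Let $\mathcal H$ be an étale groupoid over a compact space $Y$, and let $\rho:\Gamma\to\mathsf F(\mathcal H)$ be a homomorphism. Either the germ map $g\mapsto[\rho(g)]_y$ is injective for some $y\in Y$, or the support $Z$ of $\rho(A)$ is clopen and, for some $r$, $\rho|_A$ extends uniquely to a continuous morphism from the pseudogroup of $\mathcal G^{[r]}$ to that of $\mathcal H|Z$. In the second case $\rho$ differs from this extension by a commuting homomorphism of $\Gamma/A$.*

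The proof classifies the confined subgroups of $A$ and applies this to the germ stabilisers of points of $Y$. Le Boudec and Matte Bon later proved the underlying commutator lemma for all groups of homeomorphisms [LM2]. These methods need stabilisers, so they do not apply to general linear representations. To my knowledge, the best results on the linear side are the following.

- Brix and Scarparo [BS], extending [HO], studied the canonical representation of $\mathsf F(\mathcal G)$ in $C^*(\mathcal G)$ for Hausdorff $\mathcal G$. The image of the augmentation ideal is hereditary, and the group generates $C^*(\mathcal G)$ exactly when there is no invariant probability measure.
- For diagonal limits of finite alternating groups, Leinen and Puglisi [LP], following Zalesskii, showed that the ideals of the complex group algebra form a chain.
- For amenable groups, Hume [H] characterised the quasi-regular representations that weakly contain the regular one.
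- Dudko and Medynets [DM] classified the indecomposable characters of full groups of minimal $\mathbb Z$-actions. They conjectured the same description for minimal almost finite systems.

### New results

There is a canonical homomorphism
$$\Phi_r:\mathsf F(\mathcal G)\to U(C^*(\mathcal K_r)),\qquad C^*(\mathcal K_r)=\mathbb C\oplus C^*(\mathcal G^{[r]}).$$
Let $E_r$ be the C\*-algebra generated by $\Phi_r(A)$. For open $W\subset X$ put $A_W=\mathsf A(\mathcal G|W)$. Let $J_r$ be the ideal of $\mathbb C[A]$ generated by the products
$$(g_0-1)(g_1-1)\cdots(g_r-1),\qquad g_i\in A_{W_i},\quad W_0,\dots,W_r\text{ disjoint clopen sets}.\tag{1}$$
Put $J_{-1}=\mathbb C[A]$, and let $\bar J_r$ be the closure of $J_r$ in the full group C\*-algebra $C^*(A)$. A representation has *degree at most $r$* if it kills $J_r$.

**Theorem A (Unitary Extension Theorem).** *Let $B$ be any nonzero unital C\*-algebra and $\rho:\Gamma\to U(B)$ any homomorphism. Exactly one of the following holds.*

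*(i) There is a state $\varphi$ on $B$ with $\varphi(\rho(g))=0$ for all $g\ne1$.*

*(ii) For some $r\ge0$ there is a unique $*$-homomorphism $\tilde\rho:E_r\to B$ with $\tilde\rho\circ\Phi_r=\rho$ on $A$.*

*In case (ii) the following also hold.*

*(a) If $\mathcal G$ has no invariant probability measure, then $E_r=C^*(\mathcal K_r)$. Moreover $\rho(g)=\tilde\rho(\Phi_r(g))\psi(gA)$ for a homomorphism $\psi:\Gamma/A\to U(B)$ commuting with $\tilde\rho$.*

*(b) For any $\mathcal G$, if $B$ acts unitally on a Hilbert space, there is a unitary representation $\pi'$ of $A$ of degree at most $r-1$ such that $\rho|_A\oplus\pi'$ extends to a representation of $C^*(\mathcal K_r)$.*

When there is an invariant measure, the summand $\pi'$ cannot be omitted (Remark 5.2). In Section 6 we derive Matte Bon's theorem by applying Theorem A to a permutation representation.

**Theorem B.** *For $r\ge1$, $\Phi_r$ induces an isomorphism $C^*(A)/\bar J_r\cong E_r$. It carries $\bar J_{r-1}/\bar J_r$ onto a full hereditary subalgebra of $C^*(\mathcal G^{(r)})$. We have $E_r=C^*(\mathcal K_r)$ if and only if $\mathcal G$ has no invariant probability measure.*

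*Consequently, the nontrivial irreducible representations of $A$ that do not weakly contain the regular representation $\lambda$ correspond bijectively to the irreducible representations of the algebras $C^*(\mathcal G^{(r)})$, $r\ge1$.*

Let $P_r\subset C^*(A)$ be the kernel of the permutation representation on $\ell^2(X^{(r)})$.

**Theorem C.** *Suppose $\mathcal G$ is second countable, Hausdorff and amenable. The proper closed ideals of $C^*(A)$ not contained in $\ker\lambda$ are exactly the ideals $P_r$ and $P_r\cap P_0=\bar J_r$, for $r\ge0$. We have $P_1\supsetneq P_2\supsetneq\cdots$. For $r\geq 1$, we have $P_r\subset P_0$ if and only if there is an invariant probability measure. In particular:*

1. *The simple quotients of $C^*(V)$ are exactly $\mathbb C$, $\mathcal O_2$ and $C^*_\lambda(V)$.*
2. *If $A$ is the derived full group of a minimal Cantor homeomorphism, the nonzero proper closed ideals of $C^*(A)$ form the chain $P_0\supsetneq P_1\supsetneq\cdots$.*

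For finite factors, both alternatives of Theorem A can be sharpened. Call $\mathcal G$ *essentially free* if, for every invariant probability measure, almost every point has trivial isotropy.

**Theorem D.** *Let $\pi(\Gamma)$ generate a finite factor $(M,\tau)$, and put $\chi=\tau\circ\pi$. Either $\chi$ is the regular character, or $\pi|_A$ extends to a $*$-homomorphism $C^*(\mathcal K_r)\to M$ for some $r$. In the second case, if $\mathcal G$ is second countable and essentially free, then*
$$\chi(g)=\kappa(gA)\prod_{i=1}^r\mu_i(\operatorname{Fix}g)$$
*for some $r\geq 0$, ergodic invariant probability measures $\mu_i$, and an indecomposable character $\kappa$ of $\Gamma/A$.*

For almost finite groupoids $\Gamma/A$ is abelian [M], so $\kappa$ is a homomorphism to the circle. Thus for free minimal almost finite actions every indecomposable character has the form conjectured in [DM]. The theorem also covers free minimal actions of all countable groups.

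The main step is Theorem 4.3, which identifies a corner of $\mathbb C[A]/J_r$ with a corner of the algebra of $\mathcal K_r$. It plays the role of the Schur functor in the theory of polynomial representations.

## 2. Preliminaries

An *$n$-tower* consists of disjoint nonempty clopen sets $U^1,\dots,U^n$, its *levels*, identified with each other by homeomorphisms $U^1\to U^a$ whose germs lie in $\mathcal G$. Its *base* is $U^1$ and its *support* is the union of the levels. A tower can be restricted to any nonempty clopen subset of its base. By minimality, its restriction to a small neighbourhood of a base point can be extended by any given number of new levels inside a prescribed nonempty open set.

Permuting levels embeds $\operatorname{Sym}(n)$ in $\mathsf F(\mathcal G)$. For a 3-tower, the image $t$ of $(123)$ is called a *3-cycle*, and the tower is determined by $(U^1,t)$. If the base is partitioned, $t$ is the product of the 3-cycles of the restricted towers.

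By definition, $A_U$ is generated by the 3-cycles supported in $U$. Hence $gA_Ug^{-1}=A_{gU}$ for $g\in\mathsf F(\mathcal G)$, and $A_U$ is the union of the $A_W$ with $W\subset U$ clopen. If $U\neq\varnothing$, then $A_U$ contains every finite alternating group, and **$A_U$ is simple** by Nekrashevych's theorem [N].

**Lemma 2.1.** *Let $U,V\subset X$ be open.*

*(a) Finitely many elements of $\mathcal G|U$ with distinct sources and distinct ranges are germs of a single element of $A_U$.*

*(b) If $U\cap V\ne\varnothing$, then $A_{U\cup V}=\langle A_U,A_V\rangle$.*

*(c) If $g\in A$ is the identity near a finite set $Q$, then $g\in A_{X\setminus Q}$.*

Parts (a) and (c), with their proofs, are from [MB].

*Proof.* (a) If no source equals a range, take a product of 3-cycles of small disjoint towers. In general, factor the germs through a fresh set of distinct points of $U$.

(b) Take a 3-tower in $U\cup V$. After partitioning its base, we may assume that each level lies in $U$ or in $V$, and that the tower extends by levels $4,5$ inside $U\cap V$. The cycles $(a\,4\,5)$, $a=1,2,3$, generate $\operatorname{Alt}(5)$, and each lies in $A_U$ or $A_V$.

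(c) Write $g=t_n\cdots t_1$ with 3-cycles $t_i$. Let $W_0\supset Q$ be a clopen set fixed pointwise by $g$, and put $W_i=\langle t_i\rangle W_{i-1}$. If $W_0$ is small, then $W_n\ne X$. Split $t_i=t_i't_i''$ into its parts on $W_i$ and on $X\setminus W_i$. Since $t_i'$ commutes with $t_j''$ for $i\le j$, we get $g=g'g''$ with $g'\in A_{W_n}$ and $g''\in A_{X\setminus W_0}$.

The element $g'$ is the identity on $O=W_0\cup(X\setminus W_n)$. By (a), choose $h\in A_O$ with $hQ\cap W_n=\varnothing$. Then $g'=h^{-1}g'h\in A_{h^{-1}W_n}\subset A_{X\setminus Q}$. ∎

### The algebra of the symmetric power

The space $X^{\le r}$ is the quotient of $X^r$ together with an isolated point $\varnothing$. Its Boolean algebra of clopen sets is generated by the sets
$$N_W=\{Q:Q\cap W=\varnothing\},\qquad W\subset X\text{ clopen}.$$
An element $g$ has trivial germ at $Q\in X^{\le r}$ if and only if it is the identity near $Q$ in $X$. For the nontrivial direction, vary one point of $Q$ while keeping the others fixed. By Lemma 2.1(a), every element of $\mathcal K_r$ is a germ of an element of $A$, and $A$ acts minimally on $X^{(r)}$.

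Except in Section 6, a *bisection* is a homeomorphism between clopen subsets of $X^{\le r}$ that locally agrees with elements of $A$. Let $\mathcal B_r$ be the vector space spanned by symbols $[S]$, one for each bisection, subject to
$$[S]=[S|_V]+[S|_{V'}]\quad\text{whenever }\operatorname{dom}S=V\sqcup V'\text{ is a clopen partition}.$$
It is a $*$-algebra with $[S][T]=[S\circ T]$ and $[S]^*=[S^{-1}]$. Write $1_V=[\mathrm{id}_V]$ and $\Phi_r(g)=[g]$.

This is the Steinberg algebra of $\mathcal K_r$. Its enveloping C\*-algebra is the full groupoid algebra $C^*(\mathcal K_r)$, and this may be taken as the definition. The bisections with domain in $X^{(r)}$ span a dense subspace of the ideal $C^*(\mathcal G^{(r)})$. Restriction to $X^{\le r-1}$ gives a $*$-homomorphism $\mathcal B_r\to\mathcal B_{r-1}$ carrying $\Phi_r$ to $\Phi_{r-1}$.

For $g\in A_W$ we have $([g]-1)1_{N_W}=0$. If $W_0,\dots,W_r$ are disjoint, the sets $N_{W_i}$ cover $X^{\le r}$. Since the factors in (1) commute,
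$$\Phi_r(J_r)=0.\tag{2}$$

## 3. The dichotomy

**Lemma 3.1.** *Any one product (1) with all $g_i\neq1$ is nonzero and generates $J_r$.*

*Proof.* The groups $A_{W_i}$ generate their direct product, so the element is nonzero. Let $I$ be the ideal it generates. By simplicity, $g_i-1$ generates the augmentation ideal of $\mathbb C[A_{W_i}]$. So $I$ contains all products (1) for the sets $W_i$.

Given other disjoint nonempty clopen sets $W_i'$, Lemma 2.1(a) gives $h\in A$ with $hW_i\cap W_i'\ne\varnothing$ for all $i$. Conjugating by $h$, we see that $I$ contains a product $\prod(g_i'-1)$ with $1\ne g_i'\in A_{hW_i\cap W_i'}$. By the first paragraph, $I$ contains all products for the $W_i'$. ∎

The next argument is a linear counterpart of the displacement arguments in [LM1, LM2].

**Lemma 3.2.** *Let $h_1,\dots,h_n\in\Gamma\setminus\{1\}$, and let $\pi$ be a unitary representation of $\Gamma$ with $\pi(J_{n-1})\ne0$. There is a unit vector $\xi$ with $\langle\pi(h_i)\xi,\xi\rangle=0$ for all $i$. If $\pi$ is a permutation representation, $\xi$ can be taken to be a basis vector.*

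*Proof.* Choose nonempty clopen sets $\Omega_i$ such that the $2n$ sets $\Omega_i,h_i\Omega_i$ are disjoint. Fix an odd prime $\ell>n$, choose $a_i\in A_{\Omega_i}$ of order $\ell$, and put $b_i=h_ia_ih_i^{-1}$. These elements generate a finite abelian group $L$. By Lemma 3.1,
$$x=\prod_i(a_i-b_i)=\prod_i b_i(b_i^{-1}a_i-1)$$
generates $J_{n-1}$, so $\pi(x)\neq0$. Hence $L$ has a unit eigenvector $\xi$ on which $a_i$ and $b_i$ have different eigenvalues $\alpha_i\ne\beta_i$ for every $i$. The vector $\pi(h_i)\xi$ is an $\alpha_i$-eigenvector of $b_i$, so it is orthogonal to $\xi$.

Now let $\pi$ be a permutation representation, and suppose that every point is fixed by some $h_i$. In a given $L$-orbit, some $h_i$ fixes a proportion at least $1/n>1/\ell$ of the points. So $h_i$ fixes both $u$ and $a_i^ku$, for some point $u$ of the orbit and some $0<k<\ell$. Then $b_i^ku=h_ia_i^ku=a_i^ku$. As $L$ is abelian of exponent $\ell$, the elements $a_i$ and $b_i$ agree on the whole orbit. Thus $\pi(x)$ vanishes on every orbit, a contradiction. ∎

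**Corollary 3.3.** *For $\rho:\Gamma\to U(B)$, case (i) of Theorem A holds if and only if $\rho(J_r)\ne0$ for every $r$.*

*Proof.* In case (i), $\rho$ is injective on $\mathbb C[\Gamma]$. Conversely, represent $B$ faithfully and unitally, apply Lemma 3.2 to each finite subset of $\Gamma\setminus\{1\}$, and take a weak\* cluster point of the resulting vector states. ∎

## 4. The corner theorem

Fix $r\ge1$. Put $R=\mathbb C[A]/J_r$, and let $\Phi:R\to\mathcal B_r$ be the map induced by (2). Let $\omega=e^{2\pi i/3}$. For a 3-cycle $t$ define the projection
$$e(t)=\frac13\sum_{k=0}^2\omega^{-k}t^k=\frac13\sum_{k=0}^2\omega^{-k}(t^k-1).$$
Note that $t-1$ is a linear combination of $e(t)$ and $e(t^{-1})$.

### Frames

A *frame* $f$ is an unordered set of $r$ 3-towers $(U_i,t_i)$ with disjoint supports. Put
$$p_f=\prod_ie(t_i)\in R,\qquad D_f=\{Q\in X^{\le r}:Q\text{ meets every }U_i\}\cong U_1\times\dots\times U_r.$$
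The group $A$ acts on frames, and $gp_fg^{-1}=p_{gf}$.

A *box* in $D_f$ is a product $V$ of nonempty clopen sets $V_i\subset U_i$. It defines a restricted frame $f|V$. A *grid* is the partition of $D_f$ into boxes given by clopen partitions of the $U_i$. Every open cover of $D_f$ is refined by a grid.

By the definition of $J_r$,
$$(g-1)p_f=0\quad\text{if }g\in A_W\text{ and }W\cap\operatorname{supp}f=\varnothing.\tag{3}$$

Suppose $U_1$ is split in two, so that $t_1=t't''$, and put $p'=\prod_{i\ge2}e(t_i)$. Then $(t'^k-1)(t''^k-1)p'=0$, so
$$(t_1^k-1)p'=(t'^k-1)p'+(t''^k-1)p'.$$
Hence $e(t_1)p'=e(t')p'+e(t'')p'$. Iterating gives the first identity below. Distinct cells of a grid give orthogonal projections by (3), which gives the second:
$$p_f=\sum_{V\text{ in a grid}}p_{f|V},\qquad p_{f|V}\,p_{f|V'}=p_{f|V\cap V'}.\tag{4}$$
Here $p_{f|\varnothing}=0$.

Next we claim that
$$gp_f=p_f\quad\text{if }g\in A\text{ is the identity on }\operatorname{supp}f.\tag{5}$$
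Given $Q=\{x_1,\dots,x_r\}\in D_f$, Lemma 2.1(c) gives $g\in A_W$ for a clopen set $W$ missing all the points $t_i^kx_i$. By (3), $gp_{f|V}=p_{f|V}$ for all boxes $V$ in some neighbourhood of $Q$. Summing over a fine grid proves (5).

### Transport between frames

Let $f,f'$ be frames, and let $S$ be a bisection with domain in $D_f$ and range in $D_{f'}$. A *chart* for $S$ is a pair $(V,g)$, with $V\subset\operatorname{dom}S$ a box and $g\in A$, such that $g=S$ on $V$ and $g(f|V)=f'|gV$. Restricting a chart to a smaller box gives a chart.

Every $Q=\{x_1,\dots,x_r\}\in\operatorname{dom}S$ lies in a chart. Indeed, let $S$ agree near $Q$ with $h\in A$, and number the towers of $f'$ so that $hx_i\in U_i'$. By Lemma 2.1(a), some $g\in A$ agrees with $t_i'^kht_i^{-k}$ near $t_i^kx_i$ for all $i,k$. Now take $V$ small.

If $(V,g)$ and $(V,g')$ are charts, then $g^{-1}g'$ is the identity on each $V_i$ and preserves the frame $f|V$. It is therefore the identity on $\operatorname{supp}(f|V)$, and (5) gives $gp_{f|V}=g'p_{f|V}$. Together with (4), this shows that
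$$T(f',S,f)=\sum_{(V,g)}g\,p_{f|V},$$
summed over any partition of $\operatorname{dom}S$ into charts, is well defined and additive in $S$.

For charts $(V,g)$ from $f$ to $f'$ and $(V',g')$ from $f'$ to $f''$, (4) gives
$$g'p_{f'|V'}\,gp_{f|V}=g'g\,p_{f|V\cap g^{-1}V'},\qquad (gp_{f|V})^*=g^{-1}p_{f'|gV}.$$
Hence
$$T(f'',S',f')T(f',S,f)=T(f'',S'S,f),\qquad T(f',S,f)^*=T(f,S^{-1},f').\tag{6}$$

Let $M(f',f)\subset p_{f'}Rp_f$ be the span of the elements $T(f',S,f)$. We have
$$M(f'',f')M(f',f)\subset M(f'',f),\qquad M(f'|V',f|V)\subset M(f',f),\qquad gp_f\in M(gf,f).$$

### Transports span

Let $m_1,\dots,m_r$ be 6-towers with disjoint supports. They define a subgroup $L\cong\operatorname{Alt}(6)^r$ of $A$. A frame is *inside* $m=(m_i)$ if, for each $i$, one of its towers consists of three levels of $m_i$, in some order and with the induced identifications.

**Lemma 4.1.** *If $f,f'$ are inside $m$, then $p_{f'}\mathbb C[L]p_f\subset M(f',f)$.*

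*Proof.* The irreducible characters of $\operatorname{Alt}(6)$ take the following values.

| degree | 1 | 5 | 5 | 8 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|
| $(123)$ | 1 | 2 | −1 | −1 | −1 | 0 | 1 |
| $(123)(456)$ | 1 | −1 | 2 | −1 | −1 | 0 | 1 |

So $y=((123)-1)((456)-1)$ has trace $9$ in every irreducible representation other than the trivial and standard ones.

Consider the simple block of $\mathbb C[L]$ belonging to $\sigma_1\otimes\dots\otimes\sigma_r$. If some $\sigma_i$ is trivial, then $p_f$ vanishes in this block. Suppose that all the $\sigma_i$ are nontrivial and that $\sigma_j$ is not standard. The product of $y$ in factor $j$ with $(123)-1$ in all other factors lies in $J_r$ and is nonzero in the block. So the whole block lies in $J_r$. In the one remaining block every $\sigma_i$ is standard, and $p_f$ has rank one.

Thus $p_f\mathbb C[L]p_f=\mathbb Cp_f$ in $R$. Since $\operatorname{Alt}(6)$ is 3-transitive, $f'=hf$ for some $h\in L$. Therefore $p_{f'}\mathbb C[L]p_f=\mathbb C\,hp_f\subset M(f',f)$. ∎

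**Lemma 4.2.** *For all frames, $p_{f'}Rp_f=M(f',f)$.*

*Proof.* Since $p_{f'}gp_f=(p_{f'}p_{gf})(gp_f)$, it suffices to prove that $p_{f'}p_f\in M(f',f)$ for all $f,f'$.

*Step 1: make room.* Given $(Q,Q')\in D_f\times D_{f'}$, restrict $f$ and $f'$ to small boxes around these points. Their $2r$ towers then extend to 6-towers whose $6r$ new levels are pairwise disjoint and disjoint from both restricted frames. This property passes to smaller boxes. By compactness of $D_f\times D_{f'}$ and (4), we may assume that $f,f'$ themselves have such extensions $m,m'$.

*Step 2: reduce to frames that meet only in their bases.* The cycles $c_a=(a\,4\,5)$, $a=1,2,3$, generate $\operatorname{Alt}(5)$. So the elements $e(c_a^{\pm1})$ generate its augmentation ideal as a right ideal. Applying this in each $m_i$ gives
$$p_f=\sum_dp_dy_d,\qquad y_d\in\mathbb C[L].$$
Here $d$ runs over the frames inside $m$ whose towers have one of the old levels $1,2,3$ as base and the new levels $4,5$ as their other levels. By Lemma 4.1,
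$$p_f=\sum_dp_d\,(p_dy_dp_f)\in\sum_dp_d\,M(d,f).$$
Likewise, taking adjoints, $p_{f'}\in\sum_{d'}M(f',d')\,p_{d'}$. It remains to show that $p_{d'}p_d\in M(d',d)$. By Step 1, towers of $d$ and $d'$ can meet only in their bases.

*Step 3.* Subdivide $d$ and $d'$ by the atoms of the Boolean algebra generated by their $2r$ bases. By (4), we may assume that each base of $d'$ is equal to, or disjoint from, each base of $d$.

If some base of $d'$ is disjoint from all bases of $d$, then $p_{d'}p_d=0$ by (3). Otherwise the towers of $d$ and $d'$ pair off with equal bases, and each pair forms a 5-tower. Add to it the corresponding part of the unused sixth level of $m_i$. This gives $r$ disjoint 6-towers with both $d$ and $d'$ inside them, and Lemma 4.1 applies. ∎

**Theorem 4.3.** *Let $f$ be a frame, $p=p_f$ and $D=D_f$. There are a $*$-isomorphism $\theta:1_D\mathcal B_r1_D\to pRp$ and an element $v\in\mathcal B_r1_D$ such that*
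$$v^*v=1_D,\qquad vv^*=\Phi(p),\qquad \Phi(\theta(b))=vbv^*,\qquad\theta(v^*\Phi(a)v)=pap$$
*for all $b\in1_D\mathcal B_r1_D$ and $a\in R$.*

*Proof.* By additivity, $[S]\mapsto T(f,\mathrm{id}_D\,S\,\mathrm{id}_D,f)$ defines a linear map on $\mathcal B_r$. Its restriction $\theta$ to the corner is a $*$-homomorphism by (6), and it is onto by Lemma 4.2.

For every frame put $v_f=3^{r/2}\Phi(p_f)1_{D_f}$. The $3^r$ translates of $D_f$ under $\langle t_1,\dots,t_r\rangle$ are disjoint, so $v_f^*v_f=1_{D_f}$. Their union $E$ consists of the sets meeting the support of every $t_i$, so $\Phi(p_f)1_E=\Phi(p_f)$. Since $p_ft_i=\omega p_f$, all the translates contribute equally to $\Phi(p_f)1_E\Phi(p_f)$. Hence
$$v_fv_f^*=\Phi(p_f)1_E\Phi(p_f)=\Phi(p_f).$$

From the definition, $v_{f|V}=v_f1_V$ and $[g]v_f=v_{gf}[g]$. So for a chart $(V,g)$ of a bisection $S$ from $f$ to $f$,
$$\Phi(gp_{f|V})=[g]v_{f|V}v_{f|V}^*=v_{f|gV}[g]v_{f|V}^*=v_f[S|_V]v_f^*.$$
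Thus $\Phi(\theta(b))=vbv^*$ with $v=v_f$. It follows that $\theta$ is injective, with inverse $a\mapsto v^*\Phi(a)v$. This also gives the last identity, because $\Phi(p)v=v$. ∎

## 5. Proofs of Theorems A and B

For $r\ge1$, fix a frame $f$ inside a family of 6-towers, and keep the notation of Theorem 4.3. Conjugating $p$ by $L$ gives all the products $\prod e(t_i^{\pm1})$, whose span contains $\prod(t_i-1)$. By Lemma 3.1,
$$RpR=J_{r-1}/J_r.\tag{7}$$

**Proposition 5.1.** *If a unitary representation $(\pi,H)$ of $A$ has degree at most $r$, then $\pi\oplus\pi'$ extends to a representation of $C^*(\mathcal K_r)$ for some $\pi'$ of degree at most $r-1$.*

*Proof.* We use induction on $r$. For $r=0$, $\pi$ is trivial and we take $\pi'=0$.

For $r\ge1$, the orthogonal complement of $\pi(J_{r-1})H$ has degree at most $r-1$. It is handled by induction and the restriction map $\mathcal B_r\to\mathcal B_{r-1}$. By (7), we may therefore assume that $H_0=\pi(p)H$ generates $H$.

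On the algebraic tensor product $\mathcal B_r1_D\otimes H_0$ define
$$\langle b\otimes\xi,\,b'\otimes\xi'\rangle=\langle\pi\theta(b'^*b)\xi,\xi'\rangle.$$
This form is positive. Indeed, given finitely many $b_j\in\mathcal B_r1_D$, there is a compact open set $V\subset X^{(r)}$ with $1_Vb_j=b_j$ for all $j$. By minimality, there is a finite clopen partition $V=\bigsqcup V_k$ with $g_kV_k\subset D$ for some $g_k\in A$. Put $w_k=[g_k]1_{V_k}$. Then $1_V=\sum w_k^*w_k$ and $w_kb_j\in1_D\mathcal B_r1_D$, so
$$\Big\langle\sum_jb_j\otimes\xi_j,\sum_jb_j\otimes\xi_j\Big\rangle=\sum_k\Big\|\sum_j\pi\theta(w_kb_j)\xi_j\Big\|^2\ge0.$$

Let $\tilde H$ be the Hausdorff completion. Left multiplication by $\mathcal B_r$ respects adjoints, and it is bounded because $\mathcal B_r$ is spanned by partial isometries. It defines a representation $\sigma$ of $C^*(\mathcal K_r)$ on $\tilde H$. By the last identity of Theorem 4.3, the map
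$$\pi(a)\xi\mapsto\Phi(a)v\otimes\xi\qquad(a\in R,\ \xi\in H_0)$$
preserves inner products. It extends to an $A$-equivariant isometry $H\to\tilde H$.

Finally, in $\tilde H$ we have
$$\sigma(\Phi(p))(b\otimes\xi)=v(v^*b)\otimes\xi=v\otimes\pi\theta(v^*b)\xi,$$
which lies in the copy of $H$. So $p$ kills $\tilde H\ominus H$. By (7), this complement has degree at most $r-1$. ∎

*Proof of Theorem B.* By (2), $\Phi_r$ induces a surjection $C^*(A)/\bar J_r\to E_r$. Proposition 5.1, applied to a faithful representation of the domain, shows that it is injective.

Put $P=\Phi(p)$. Theorem 4.3 gives $PC^*(\mathcal K_r)P\subset E_r$. By (7), the image of $\bar J_{r-1}$ is the closed span of $E_rPE_r$, which is therefore hereditary. It generates the same closed ideal of $C^*(\mathcal K_r)$ as $1_D=v^*Pv$. By minimality this ideal is $C^*(\mathcal G^{(r)})$.

A nontrivial irreducible representation that does not weakly contain $\lambda$ kills some $J_r$, by Corollary 3.3. For the least such $r$, it corresponds to an irreducible representation of $\bar J_{r-1}/\bar J_r$. Conversely, every irreducible representation of this subquotient arises in this way. A full hereditary subalgebra has the same spectrum as the ambient algebra, so we obtain the stated bijection.

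Suppose there is no invariant probability measure. Let $W$ be a nonempty clopen set and put $q=1-1_{N_W}$. For finite $F\subset A_W$, the element
$$\Delta_F=\sum_{g\in F}(1-[g])^*(1-[g])$$
lies in the corner $qC^*(\mathcal K_r)q$. We claim that some $\Delta_F$ is invertible in this corner.

If not, weak\* compactness gives a state of the corner vanishing on every $\Delta_F$. This state is invariant under conjugation by $A_W$, so it gives an $A_W$-invariant probability measure on $X^{\le r}\setminus N_W$. Averaging the normalised counting measures of the sets $Q\cap W$ gives an $A_W$-invariant probability measure $\mu_W$ on $W$. It is $\mathcal G|W$-invariant by Lemma 2.1(a). Choose a finite clopen partition $X=\bigsqcup X_k$ and $g_k\in A$ with $g_kX_k\subset W$. Then $E\mapsto\sum_k\mu_W(g_k(E\cap X_k))$ is a nonzero finite $\mathcal G$-invariant measure, a contradiction.

The claim gives $q\in C^*(\Delta_F)\subset E_r$. Hence $E_r$ contains every $1_V$, and therefore every $[S]$.

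Conversely, let $\mu$ be an invariant probability measure. Viewing points as singletons, we get a representation of $C^*(\mathcal K_r)$ on $L^2(X,\mu)$. The line of constants is invariant under $E_r$ but not under all the $1_V$. So $E_r\ne C^*(\mathcal K_r)$. ∎

*Proof of Theorem A.* By (2) and Theorem B, the map $\tilde\rho$ exists for a given $r$ exactly when $\rho(J_r)=0$. (For $r=0$ this is trivial.) Corollary 3.3 now gives the dichotomy, and Proposition 5.1 gives (b).

In (a), the equality $E_r=C^*(\mathcal K_r)$ is in Theorem B. The unitaries $\rho(g)$ and $\tilde\rho(\Phi_r(g))$ induce the same automorphism of $\rho(A)$. So $\psi(g)=\tilde\rho(\Phi_r(g))^*\rho(g)$ commutes with $\rho(A)$, and hence with the range of $\tilde\rho$. It follows that $\psi$ is a homomorphism, and it is trivial on $A$. ∎

**Remark 5.2.** Let $\mu$ be an ergodic invariant probability measure. The representation on the space $L_0^2(X,\mu)$ of mean-zero functions has degree at most one, but it extends to no $C^*(\mathcal K_r)$.

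Indeed, by Theorem B an extension $\sigma$ would kill the ideals $C^*(\mathcal G^{(j)})$ for $j=r,\dots,2$ in turn, so we may take $r=1$. The projections $q_W=1-\sigma(1_{N_W})$ are then additive in $W$. By ergodicity, $q_X=1$, and the functions in the range of $q_W$ are constant off $W$. Applying this also to $X\setminus W$, we find that the range of $q_W$ is $L_0^2(W)$ or $L_0^2(W)\oplus\mathbb Cu_W$, where $u_W=\mathbf 1_W-\mu(W)$. For a partition of $X$ into three nonempty clopen sets, a codimension count shows that the second case occurs at least twice. This is impossible, because $\langle u_W,u_{W'}\rangle=-\mu(W)\mu(W')\ne0$.

## 6. Recovering Matte Bon's theorem

The following derivation does not use the classification of confined subgroups.

Let $\rho:\Gamma\to\mathsf F(\mathcal H)$ be as in the Extension Theorem, and put $\Sigma_y=\{g\in\Gamma:[\rho(g)]_y=y\}$. Assume that no germ map is injective, that is, $\Sigma_y\ne1$ for all $y$. The condition $g\in\Sigma_y$ is open in $y$. By compactness, there are $h_1,\dots,h_n\ne1$ such that every $\Sigma_y$ contains some $h_i$.

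The $\Sigma_y$ are the stabilisers for the action of $\Gamma$ on the set $\mathcal H$ by left multiplication. By Lemma 3.2, the representation $\pi$ on $\ell^2(\mathcal H)$ kills $J_n\subset J_{n-1}$. By Theorem A(b), $\pi|_A$ is contained in $\sigma\circ\Phi_n$ for a representation $\sigma$ of $C^*(\mathcal K_n)$.

**The map $q$.** Fix $y$, and let $\nu$ be the probability measure on $X^{\le n}$ with $\nu(V)=\|\sigma(1_V)\delta_y\|^2$. For a 3-cycle $t$,
$$\|\pi(t)\delta_y-\delta_y\|^2\le4\,\nu\{Q:Q\cap\operatorname{supp}t\ne\varnothing\}.$$
The left side is $0$ or $2$. So $t\in\Sigma_y$ whenever the measure on the right is less than $1/2$.

The set $Q_0=\{x:\nu\{Q:x\in Q\}\ge1/6\}$ has at most $r=6n$ points. If a 3-tower avoids $Q_0$, the preceding criterion applies to its small restrictions around every base point. Hence $A_{X\setminus Q_0}\le\Sigma_y$. By Lemma 2.1(b), there is a smallest finite set $q(y)$ with
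$$A_{X\setminus q(y)}\le\Sigma_y.\tag{8}$$
The map $q:Y\to X^{\le r}$ is $\Gamma$-equivariant.

**Continuity.** Let $W$ be a nonempty clopen set. By compactness, there is a finite set $F\subset A_W$ preserving no nonempty subset of $W$ with at most $r$ points. Then
$$q(y)\in N_W\ \Longrightarrow\ F\subset\Sigma_y\ \Longrightarrow\ \rho(F)\text{ fixes }y\ \Longrightarrow\ q(y)\in N_W.$$
The second condition is open and the third is closed. So $q^{-1}(N_W)$ is clopen, and $q$ is continuous. In particular $Z=\{y:q(y)\ne\varnothing\}$, which is the support of $\rho(A)$, is clopen.

**The extension.** By (8) and Lemma 2.1(c), for $g\in A$ the germ $[\rho(g)]_y$ depends only on $y$ and $[g]_{q(y)}$. Hence
$$\tilde\rho(S)=\{[\rho(g)]_y:\ g\in A,\ y\in Y,\ [g]_{q(y)}\in S\}$$
sends open bisections of $\mathcal K_r$ to open bisections of $\mathcal H$, preserves products and unions, and extends $\rho|_A$. Its restriction to $\mathcal G^{[r]}$ is the required morphism.

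If another extension has spatial map $q'$, then $A_{X\setminus q'(y)}\le\Sigma_y\cap A\le\operatorname{Stab}(q'(y))$. This forces $q'=q$. The morphism is then determined, since every open bisection is a union of restrictions of elements of $A$.

Finally, $\psi(g)=\tilde\rho(g)^{-1}\rho(g)$ centralises $\rho(A)$ and preserves the fibres of $q$. So it centralises $\tilde\rho(\Gamma)$ and defines a homomorphism on $\Gamma/A$. ∎

## 7. Proof of Theorem C

We use the standard fact that a second countable, Hausdorff, amenable, minimal and effective étale groupoid has a simple C\*-algebra [BCFS].

For a frame $f$, the restriction $\mathcal G^{(r)}|D_f$ is isomorphic to the restriction of $\mathcal G^r\rtimes\operatorname{Sym}(r)$ to $U_1\times\dots\times U_r$. So it is Hausdorff and amenable, and it is also minimal and effective. Its C\*-algebra is a full corner of $C^*(\mathcal G^{(r)})$. By Theorem B, each $\bar J_{r-1}/\bar J_r$ is simple.

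Call a representation *homogeneous of degree $r$* if it kills $J_r$ and $J_{r-1}$ acts nondegenerately. By simplicity of $\bar J_{r-1}/\bar J_r$, all nonzero such representations have the same kernel, namely $\{a:a\bar J_{r-1}\subset\bar J_r\}$.

The representation $\ell^2(X^{(r)})$ is homogeneous of degree $r$. It kills $J_r$ by (2). Given $\xi\ne0$, choose disjoint clopen sets $W_1,\dots,W_r$ such that $\xi$ is nonzero on the set of those $Q$ that meet every $W_i$. Each $A_{W_i}$ has only infinite orbits on this set, so it fixes no nonzero $\ell^2$ function there. We can therefore choose $g_i\in A_{W_i}$ successively so that $\prod(g_i-1)\xi\neq0$.

So the common kernel is $P_r$, the ideals $P_r$ are distinct, and the primitive ideals containing $\bar J_r$ are $P_0,\dots,P_r$.

We next show that $P_{r+1}\subset P_r$ for $r\ge1$. By the Baire theorem, there is a set $Q$ of $r$ points with trivial isotropy lying in distinct orbits. Let $x_n\notin Q$ converge to a point of $Q$, and put $Q_n=Q\cup\{x_n\}$. If $gQ=Q$, then $g$ is the identity near $Q$, so eventually $gQ_n=Q_n$. If $gQ\ne Q$, then eventually $gQ_n\ne Q_n$. Hence $\ell^2(AQ)$, whose kernel is $P_r$, is weakly contained in $\ell^2(X^{(r+1)})$.

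If $\mu$ is an invariant probability measure, then $\ell^2(X)$ and $L^2(X,\mu)$ are both representations of the simple algebra $C^*(\mathcal G)$. The second has an $A$-fixed vector, so $P_1\subset P_0$. If there is no such measure, then $C^*(A)/\bar J_r=\mathbb C\oplus C^*(\mathcal G^{[r]})$. For $r\geq1$ the representation $\ell^2(X^{(r)})$ kills the first summand, so $P_r\not\subset P_0$.

By Corollary 3.3, a proper closed ideal is not contained in $\ker\lambda$ exactly when it contains some $J_r$. It is then an intersection of some of $P_0,\dots,P_r$. This gives the stated list.

For the Cuntz groupoid, $A=V$, $C^*(\mathcal G)=\mathcal O_2$, and there is no invariant probability measure. The ideal $\ker\lambda$ is maximal because $V$ is C\*-simple [LM1]. So the maximal ideals are $P_0$, $P_1$ and $\ker\lambda$, which proves assertion 1. For a minimal homeomorphism, there is an invariant measure and $A$ is amenable [JM]. So $\ker\lambda=0$, which proves assertion 2. ∎

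## 8. Proof of Theorem D

Assume that $\chi(g)\ne0$ for some $g\ne1$. For open $U$, let $z(U)\in\pi(A_U)''$ be the projection onto the $A_U$-fixed vectors. Projections of this kind are also central in [DM]. By Lemma 2.1(b),
$$z(U\cup V)=z(U)\wedge z(V)\quad\text{if }U\cap V\ne\varnothing.\tag{9}$$
We use Kaplansky's formula $\tau(e\vee e')+\tau(e\wedge e')=\tau(e)+\tau(e')$ for projections.

**Step 1: $z(\Omega)\ne0$ for some nonempty clopen set $\Omega$.** Choose $\Omega$ with $g\Omega\cap\Omega=\varnothing$, and put $N=\pi(A_\Omega)''$.

Suppose $N$ is of type II. For any $n$, write $1=e_1+\dots+e_n$ with equivalent projections $e_i\in N$. The projections $e_i'=\pi(g)e_i\pi(g)^*$ commute with $N$, so $q=\sum e_ie_i'$ is a projection of trace $1/n$. Then
$$\chi(g)=\sum_i\tau(e_i\pi(g)e_i)=\tau(q\pi(g)),$$
so $|\chi(g)|\le1/n$ for all $n$. This is a contradiction.

Thus $N$ has a nonzero summand of the form $M_d(C(T))$. The simple group $A_\Omega$ contains all finite alternating groups, so its finite-dimensional representations are trivial. It therefore acts trivially on this summand, and $z(\Omega)\ne0$.

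**Step 2: $z(U\setminus\{x\})=z(U)$ for clopen $U$ and $x\in U$.** Let $x_1,x_2,\dots$ be distinct points of the orbit of $x$ in $U$. The projections $z(U\setminus\{x_n\})$ are conjugate to $z(U\setminus\{x\})$ under $A_U$. So they have a common trace $\tau(z(U))+\varepsilon$, with $\varepsilon\geq0$. Put $U_n=U\setminus\{x_1,\dots,x_n\}$. By (9) and Kaplansky's formula,
$$\tau(z(U_{n+1}))\ge\tau\big(z(U_n)\vee z(U\setminus\{x_{n+1}\})\big)=\tau(z(U_n))+\varepsilon.$$
Traces are bounded by $1$, so $\varepsilon=0$.

**Step 3: $z(U\cup V)=z(U)z(V)$ for disjoint nonempty clopen sets.** The two projections on the right commute, and their product $q$ dominates $z(U\cup V)$.

Fix $x\in U$. Take a 3-tower with base $W\subsetneq U$ containing $x$ and with its other levels in $V$, and let $t$ be its 3-cycle. The set $tU$ lies in $U\cup V$ and meets both $U$ and $V$. So $q\wedge z(tU)=z(U\cup V)$ by (9). Both $q$ and $z(tU)$ are dominated by $z(U\setminus W)$, and $z(tU)$ is conjugate to $z(U)$. Hence
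$$\tau(z(U\cup V))\ge\tau(q)+\tau(z(U))-\tau(z(U\setminus W)).$$
As $W$ shrinks to $x$, the projection $z(U\setminus W)$ decreases to $z(U\setminus\{x\})=z(U)$. So $z(U\cup V)=q$.

**Step 4: the extension.** By Step 3, the projections $z(U)$, for $U$ clopen, commute and turn unions into products. The space of closed subsets of $X$ is the inverse limit of the power sets of the clopen partitions of $X$. It therefore carries a projection-valued Borel measure $m$, with values in $\pi(A)''$, such that
$$m\{C:C\cap U=\varnothing\}=z(U).$$
This measure is $\Gamma$-equivariant, so $\nu=\tau\circ m$ is $\Gamma$-invariant.

We claim that $\nu$-almost every $C$ disjoint from $\Omega$ is finite. Cover $X\setminus\Omega$ by finitely many bases of 3-towers whose other levels lie in $\Omega$. Partition one such base $W$ into clopen sets $W_i$. Let $E_I$ be the event that $C$ misses $\Omega$ and meets exactly those $W_i$ with $i\in I$.

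Rotating the restricted towers over these $W_i$ independently gives $3^{|I|}$ translates of $E_I$. All these translates, over all $I$, are disjoint. Thus $\sum_I3^{|I|}\nu(E_I)\le1$. Refining the partition, we get
$$\nu\{C:C\cap\Omega=\varnothing,\ |C\cap W|\ge n\}\le3^{-n},$$
which proves the claim.

By Step 1, $m(X^{(r)})\ne0$ for some $r\ge0$. This projection commutes with $\pi(\Gamma)$, so it equals $1$.

Suppose $a\in A$ fixes a clopen set $V\subset X^{\le r}$ pointwise. By Lemma 2.1(c), $V$ is covered by finitely many sets $N_W$ with $a\in A_W$. So $\pi(a)m(V)=m(V)$. It follows that $\sigma([a]1_V)=\pi(a)m(V)$ defines a $*$-homomorphism $\sigma:C^*(\mathcal K_r)\to\pi(A)''$ extending $\pi|_A$.

As in Theorem A(a), $\psi(g)=\sigma([g])^*\pi(g)$ is a representation of $\Gamma/A$ commuting with $\pi(A)$. The commuting algebras $\pi(A)''$ and $\psi(\Gamma)''$ generate $M$, so both are factors. By uniqueness of the trace on a finite factor,
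$$\chi(g)=\kappa(gA)\,\tau(\sigma([g])),$$
where $\kappa=\tau\circ\psi$ is indecomposable.

**Step 5: the formula.** Now let $\mathcal G$ be second countable and essentially free, so that $A$ is countable. The case $r=0$ is clear, so let $r\geq1$. The measure $\nu$ on $X^{(r)}$ is $A$-ergodic because $\pi(A)''$ is a factor. Let $\tilde\nu$ be its symmetric lift to the set $O\subset X^r$ of tuples with distinct entries. By Lemma 2.1(a), any injective Borel map between subsets of $O$ that is piecewise given by elements of $A^r$ preserves $\tilde\nu$.

For $h\in A$ and $i\ne j$, the set $\{x\in O:x_j=hx_i\}$ is null. To see this, enumerate in a Borel way the points of the orbit of $x_j$ that are not entries of $x$. Replacing $x_j$ by the $k$-th such point is injective on this set, since $x_j$ is determined by $x_i$. As $k$ varies, we get infinitely many disjoint images of equal measure.

So almost every tuple has its entries in distinct orbits. Hence $\tilde\nu$ is $A^r$-invariant, and it is ergodic under $A^r\rtimes\operatorname{Sym}(r)$. It is therefore the symmetrisation of an $A^r$-ergodic measure $\eta$. Each marginal $\mu_i$ of $\eta$ is ergodic. For Borel $E\subset X^{r-1}$, the invariant measure $\eta(\,\cdot\times E)$ is dominated by $\mu_1$, so it is a multiple of $\mu_1$. By induction, $\eta=\mu_1\times\dots\times\mu_r$.

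Let $g\in\Gamma$. The open set $\{Q:gQ\ne Q\}$ is a countable disjoint union of clopen sets $V$ with $gV\cap V=\varnothing$, and for these $\tau(\sigma([g]1_V))=0$. Almost every $Q$ with $gQ=Q$ is fixed pointwise, since its points lie in distinct orbits. By essential freeness, $g$ has trivial germ at almost every such $Q$. Therefore
$$\tau(\sigma([g]))=\nu\{Q:Q\subset\operatorname{Fix}g\}=\prod_{i=1}^r\mu_i(\operatorname{Fix}g).\qquad∎$$
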